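# Füredi's chain partition conjecture holds for large n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $n$, the Boolean lattice $2^{[n]}$ can be partitioned into $\binom n{\lfloor n/2\rfloor}$ chains whose sizes differ by at most one, as Füredi conjectured in 1985. More generally, $r$-chain-free families impose necessary conditions on the sizes of the chains in a partition, and Griggs conjectured that these conditions are sufficient. We show that every list of sizes that satisfies them with an arbitrarily small fixed margin is realized exactly. It follows that Griggs's conjecture holds asymptotically.

## 1. Introduction

Put
$$m=\lfloor n/2\rfloor,\qquad M=\binom nm,\qquad s=2^n/M\sim\sqrt{\pi n/2}.$$
A family in $2^{[n]}$ is *$r$-chain-free* if it contains no chain of $r+1$ sets. Extending Sperner's theorem, Erdős [5] proved that the largest such family has size $E(r)$, the sum of the $r$ largest binomial coefficients $\binom nj$. We set $E(r)=2^n$ for $r>n$.

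Bounds of this kind, including the Meshalkin-type bounds of Beck and Zaslavsky [1], are usually proved by averaging over chains. The integral counterpart of averaging is a partition into chains. A partition with sizes $\mu=(\mu_1,\mu_2,\dots)$ bounds the size of every $r$-chain-free family by
$$H_\mu(r)=\sum_i\min(\mu_i,r).$$
Call an integer partition $\mu$ of $2^n$ *realizable* if $2^{[n]}$ can be partitioned into chains of sizes $\mu_1,\mu_2,\dots$. Every realizable $\mu$ satisfies
$$H_\mu(r)\ge E(r)\qquad\text{for all integers } r\ge1. \tag{1}$$
The symmetric chain decomposition [2] gives equality for every $r$. Hence (1) says that $\mu$ is dominated by the list of sizes in that decomposition.

**Conjecture (Füredi [6], 1985).** The lattice $2^{[n]}$ can be partitioned into $M$ chains, each of size $\lfloor s\rfloor$ or $\lceil s\rceil$.

**Conjecture (Griggs [8], 1988).** Every partition $\mu$ of $2^n$ satisfying (1) is realizable.

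### Previous results

Hsu, Logan, Shahriari and Towse [10] found partitions into $M$ chains with sizes between $\frac12\sqrt n+O(1)$ and $O(\sqrt{n\log n})$. Tomon [14, 15] improved the bounds to $0.8\sqrt n$ and $O(\sqrt n)$. The best previous result is due to Sudakov, Tomon and Wagner [16]: there is a partition into $M$ chains, all but an $n^{-1/8+o(1)}$ proportion of which have size $s(1+O(n^{-1/16}))$.

Exact results were known for shorter chains. Lonc [11] proved that, for fixed $\ell$ and large $n$, there is a partition in which all chains but at most one have size $\ell$. Tomon [15] extended this to $\ell$ up to a small constant times $\sqrt n$.

### New results

**Theorem 1.** For every $\delta>0$ there is an $n_0$ such that the following holds for $n\ge n_0$. Every partition $\mu$ of $2^n$ with
$$H_\mu(r)\ge\min\{(1+\delta)E(r),\ rM,\ 2^n\}\qquad\text{for all integers }r\ge1 \tag{2}$$
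is realizable.

Since $E(r)\le\min\{rM,2^n\}$, condition (2) with $\delta=0$ is exactly Griggs's condition (1).

**Corollary 2.** For all sufficiently large $n$:

(a) Füredi's conjecture holds. More generally, for every $N$ with $M\le N\le2^n$, there is a partition of $2^{[n]}$ into $N$ chains whose sizes differ by at most one.

(b) Every partition of $2^n$ into parts of size at most $s$ is realizable.

*Proof.* In (a), $H_\mu(r)=\min\{rN,2^n\}$. In (b), $H_\mu(r)\ge\min\{r/s,1\}\,2^n=\min\{rM,2^n\}$. Apply Theorem 1 with $\delta=1$. ∎

**Corollary 3.** Let $\gamma>0$ and let $n$ be sufficiently large. If a partition $(\mu_1,\dots,\mu_N)$ of $2^n$ satisfies (1), then $2^{[n]}$ can be partitioned into possibly empty chains $C_1,\dots,C_N$ with
$$\sum_i\big||C_i|-\mu_i\big|\le\gamma2^n .$$

We do not settle Griggs's conjecture exactly, nor Füredi's conjecture for small $n$.

### Method

As in [16], we cut chains and glue the pieces together. The new point is that the gluing can be done with no loss. We construct a chain partition of the central levels in which the chains of each shape are very evenly distributed in every level (Section 3). Evenly distributed pieces can be joined by perfect matchings whenever their ranks are at least $81$ apart (Sections 2 and 4). What remains is a packing problem for intervals of integers (Sections 5 and 6).

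Throughout, $n$ is large, and $a=(1\pm\eta)b$ means $|a-b|\le\eta b$. Intervals are intervals of integers, and the length $|I|$ is the number of points of $I$. For a weight function $w$ we write $w(X)=\sum_{x\in X}w(x)$.

## 2. Even families

Let $L_j$ be the family of $j$-subsets of $[n]$, and put
$$g=40,\qquad G=2g+1,\qquad T=\lfloor\sqrt{n\ln n}\rfloor .$$
We use the standard estimate
$$|L_{m+t}|=(1+o(1))Me^{-2t^2/n}\qquad\text{uniformly for }|t|\le T. \tag{3}$$
It implies that, for fixed $x>0$ and $r\sim x\sqrt n$,
$$E(r)=(1+o(1))M\sqrt n\int_0^xe^{-y^2/2}\,dy. \tag{4}$$

The *rank* $\rho(x)$ of a set $x$ is the integer in $[-T,T]$ closest to $|x|-m$. The *layer* $A_t$ consists of the sets of rank $t$. Thus $A_t=L_{m+t}$ for $|t|<T$, while $A_T$ and $A_{-T}$ are the two tails of the lattice. Every layer has at least $Mn^{-3}$ members by (3). By Chernoff's bound, $|A_{\pm T}|=O(2^nn^{-2})=o(M)$.

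A *test* for $A_t$ is a set $z$ of size $m+t+g$ (allowed if $t<T$) or of size $m+t-g$ (allowed if $t>-T$). For a test $z$ of size $k$ and $x\in A_t$, define
$$w_z(x)=\frac{|L_k|}{\#\{z'\in L_k: z'\text{ is comparable with }x\}}$$
if $x$ is comparable with $z$, and $w_z(x)=0$ otherwise. The denominator is at least $(n/3)^g/g!\ge n^{39}$, so
$$0\le w_z(x)\le Mn^{-39},\qquad \sum_{z\in L_k}w_z(x)=|L_k|. \tag{5}$$

A family $X\subseteq A_t$ is **$\eta$-even** if $w_z(X)=(1\pm\eta)|X|$ for every test $z$ for $A_t$. By (5) and symmetry, every layer is $0$-even. A disjoint union of $\eta$-even subfamilies of a layer is $\eta$-even.

**Lemma 4.** Let $X\subseteq A_t$ and $Y\subseteq A_{t'}$ be $n^{-2}$-even, where $t'-t\ge G$ and $|X|=|Y|\ge3$. Then there is a bijection $f:X\to Y$ with $x\subset f(x)$ for all $x$.

*Proof.* We first record an expansion estimate. Let $0<k<n$, and let $F\subseteq L_k$ have density $\alpha$. Then its upper shadow in any higher level has density at least
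$$\varphi(\alpha)=\alpha+\alpha(1-\alpha)/n. \tag{6}$$

To see this, call two $k$-sets adjacent if their union has size $k+1$. Let $(x,x')$ be a uniformly random ordered adjacent pair, and put $\pi=\Pr(x\in F,\ x'\notin F)$. Since $x\cup x'$ is uniform in $L_{k+1}$, the shadow in $L_{k+1}$ has density at least $\alpha+\pi$.

Now join two independent uniform $k$-sets by a uniformly random shortest path of adjacent sets. The path has at most $n$ steps. Conditional on its length, each step is a uniform ordered adjacent pair, by symmetry. Hence $\alpha(1-\alpha)\le n\pi$. This proves (6) for $L_{k+1}$. In particular, taking shadows does not decrease density, so (6) holds in all higher levels. By complementation it also holds for lower shadows.

Suppose that there is no perfect matching between $X$ and $Y$. By Hall's theorem there are subsets of $X$ and $Y$, of total size $|X|+1$, with no containment between them. Each has fewer neighbours than elements. Let $S$ be the smaller one, so that $\sigma=|S|/|X|\le2/3$. We assume $S\subseteq X$; the other case is the same with containments reversed.

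Put $\eta=n^{-2}$, $k=m+t+g$ and $k'=m+t'-g>k$. Let $F\subseteq L_k$ and $F'\subseteq L_{k'}$ be the upper shadows of $S$. By (5),
$$|S||L_k|=\sum_{z\in F}w_z(S)\le(1+\eta)|X||F|.$$
So $F$ has density at least $\sigma/(1+\eta)$. As $\varphi$ is increasing on $[0,1]$, the density of $F'$ is at least $\frac{\sigma}{1+\eta}(1+\frac1{3n})$.

Every member of $Y$ that contains a member of $F'$ lies in the neighbourhood $\Gamma$ of $S$. Therefore
$$(1-\eta)|Y||F'|\le\sum_{z\in F'}w_z(Y)=\sum_{z\in F'}w_z(\Gamma)\le|\Gamma||L_{k'}|.$$
It follows that $|\Gamma|\ge\frac{1-\eta}{1+\eta}(1+\frac1{3n})|S|\ge|S|$, a contradiction. ∎

We use Chernoff's inequality in the following form. Suppose that a nonnegative random variable $Z$ satisfies
$$\mathbb E\,e^{\theta Z/\omega}\le\exp\big((e^\theta-1)\,\mathbb EZ/\omega\big)\qquad\text{for all real }\theta.$$
Then, for $0<\xi<1$,
$$\Pr\big(|Z-\mathbb EZ|>\xi\,\mathbb EZ\big)\le2\exp\Big(-\frac{\xi^2\,\mathbb EZ}{3\omega}\Big). \tag{7}$$
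This applies to $Z=w(S)$ when $0\le w\le\omega$ and $S$ is a uniformly random subset of a given size. Indeed, exponential moments for sampling without replacement are at most those for sampling with replacement [9, Theorem 4].

A **piece** is a nonempty chain whose members have distinct ranks forming an interval. A **bundle** is a collection of pairwise disjoint pieces with the same rank interval. Its *size* is the number of pieces, and its *section* at $t$ is the family of their members of rank $t$. A bundle is $\eta$-even if all its sections are. Restricting every piece to the same subinterval of ranks preserves evenness.

**Lemma 5.** Let $\eta\le1/2$. An $\eta$-even bundle of size $q_1+\dots+q_k$, where each $q_i$ is an integer at least $Mn^{-20}$, can be partitioned into $(\eta+n^{-4})$-even bundles of sizes $q_1,\dots,q_k$.

*Proof.* Choose a uniformly random partition with these sizes. For a section of the $i$th part and a test $z$, the expected $w_z$-weight is $(1\pm\eta)q_i\ge Mn^{-20}/2$. By (5) and (7), the relative deviation from this mean exceeds $n^{-5}$ with probability at most $2e^{-n^9/6}$. Take a union bound over the at most $n^{20}(2T+1)2^n$ choices of part, section and test. ∎

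## 3. An even chain partition of the central levels

We need a random matching between consecutive levels for which the set of covered vertices is well distributed. We use a determinantal measure; see Lyons [12]. Concentration for random matroid bases is also a familiar tool in randomized rounding [3]. The case we need has a short direct proof.

**Lemma 6.** Let $m\le j<n$ and $p=|L_{j+1}|/|L_j|$. There is a random matching of all of $L_{j+1}$ into $L_j$, along containments, whose image $S\subseteq L_j$ has the following property. For every $w:L_j\to[0,\omega]$, the variable $Z=w(S)$ has mean $p\,w(L_j)$ and satisfies (7).

*Proof.* Let $U_j$ be the inclusion matrix with rows indexed by $L_{j+1}$ and columns by $L_j$. Comparing entries gives
$$U_jU_j^{\mathsf T}=(2j+2-n)\,\mathrm{Id}+U_{j+1}^{\mathsf T}U_{j+1}.$$
This matrix is positive definite, so $U_j$ has full row rank. Let $V$ be a matrix whose rows form an orthonormal basis of the row space of $U_j$.

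Choose a set $S$ of $|L_{j+1}|$ columns with probability $\det(V_S)^2$. These probabilities sum to $1$ by the Cauchy–Binet formula. If $\det V_S\neq0$, the corresponding minor of $U_j$ is nonzero, so $L_{j+1}$ can be matched onto $S$. Fix one such matching for each $S$.

The orthogonal projection $V^{\mathsf T}V$ commutes with permutations of $[n]$ and has trace $|L_{j+1}|$. Hence all its diagonal entries equal $p$. Let $Y$ be a diagonal matrix with positive entries $y_x$. Cauchy–Binet, followed by the inequality $a\le e^{a-1}$ for each eigenvalue, gives
$$\mathbb E\prod_{x\in S}y_x=\det(VYV^{\mathsf T})\le\exp\operatorname{tr}(VYV^{\mathsf T}-\mathrm{Id})=\exp\Big(p\sum_x(y_x-1)\Big).$$
Differentiating the first equality at $Y=\mathrm{Id}$ shows that $\Pr(x\in S)=p$. Now take $y_x=e^{\theta w(x)/\omega}$. By convexity, $y_x-1\le(e^\theta-1)w(x)/\omega$, which gives the hypothesis of (7). ∎

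Fix a constant $K_0>0$ and put $K=\lfloor K_0\sqrt n\rfloor$. Implied constants may depend on $K_0$. The **core** is $\bigcup_{|t|\le K}A_t$. Define
$$\alpha_t^\pm=\frac{|A_{\pm t}|-|A_{\pm(t+1)}|}M\quad(0\le t<K),\qquad \alpha_K^\pm=\frac{|A_{\pm K}|}M.$$
In Lemma 6 we have $1-p=(2j+1-n)/(j+1)$, which is either $0$ or at least $1/n$. Thus each $\alpha^\pm_t$ is either $0$ or $\Omega(1/n)$, and it is positive for $t\ge1$. Moreover,
$$\alpha_t^\pm=(1+o(1))\frac{4t+O(1)}n\,e^{-2t^2/n}\quad(t<K),\qquad \alpha_K^\pm=(1+o(1))e^{-2K_0^2}. \tag{8}$$

**Lemma 7.** The core can be partitioned into $M$ pieces, each meeting $A_0$, with the following property. For all $0\le a,b\le K$, the pieces with rank interval $[-a,b]$ form an $n^{-4}$-even bundle $\mathcal C_{a,b}$ of size $(1\pm n^{-4})M\alpha_a^-\alpha_b^+$.

*Proof.* For $0\le t<K$, match $A_{t+1}$ into $A_t$ by Lemma 6. Match $A_{-t-1}$ into $A_{-t}$ by the same lemma and complementation. Make all $2K$ choices independently. The matchings partition the core into $M$ pieces through $A_0$. If $\alpha_a^-\alpha_b^+=0$, then $\mathcal C_{a,b}$ is empty.

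Fix $a,b$ with $\alpha_a^-\alpha_b^+>0$, and fix $t\in[-a,b]$. Assume $t\ge0$; the other case is symmetric. Let $w$ be either the constant $1$ on $A_t$ or $w_z$ for a test $z$. In both cases $w(A_t)=|A_t|$ and $w\le Mn^{-39}$.

First reveal the matchings between ranks $0$ and $t$. Give the chain through each $x\in A_t$ the weight $w(x)$, and discard the chains that do not reach $A_t$. Next reveal the higher matchings one at a time, going upward. Then reveal the matchings below rank $0$ one at a time, going downward. At each step keep only the chains that behave as the interval $[-a,b]$ requires: they continue until the relevant endpoint, and then stop. There are at most $2K$ such steps.

Before a step, the retained chains have distinct, known endpoints in the relevant layer. The new matching is independent of everything revealed so far, and its parameter $p$ is at least $1/2$. Suppose that the retained weight is at least $Mn^{-3}$. Apply Lemma 6 with $\xi=n^{-6}$. With conditional probability at least $1-e^{-n^2}$, the fraction of this weight that continues is $(1\pm n^{-6})p$. If stopping is required, then $1-p\ge1/n$, so the fraction that stops is $(1\pm n^{-5})(1-p)$.

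The product of $|A_t|$ and all the relevant factors $p$ or $1-p$ is exactly $M\alpha_a^-\alpha_b^+=\Omega(Mn^{-2})$. So, as long as no step fails, the retained weight stays above $Mn^{-3}$. Its final value is
$$\big(1+O(n^{-9/2})\big)M\alpha_a^-\alpha_b^+ .$$
This is the $w$-weight of the section of $\mathcal C_{a,b}$ at $t$. By a union bound, with positive probability the estimate holds for all $a,b,t,w$ at once. Taking $w=1$ gives the sizes, and then taking $w=w_z$ gives evenness. ∎

## 4. Assembling pieces

Put $B=\lceil Mn^{-8}\rceil$. We shall distribute pieces among *boxes*. The **load** of a box is the total number of sets in its pieces. A box is **separated** if the rank intervals of any two of its pieces are at distance at least $G$. We do not require different pieces in a box to be comparable.

**Lemma 8.** Let $2^{[n]}$ be partitioned into pieces. Suppose that, for each interval $I$, the pieces with rank interval $I$ form an $n^{-3}$-even bundle $\mathcal P_I$ that is empty or has size at least $B$. If the pieces can be distributed among separated boxes with positive loads $\mu_1,\mu_2,\dots$, then $\mu$ is realizable.

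*Proof.* The *pattern* of a box is the increasing sequence of the rank intervals of its pieces. We first reduce to at most $n^3$ distinct patterns.

Form an acyclic digraph with a source, a sink, and vertices $(I,\ell)$, where $I\subseteq[-T,T]$ is an interval and $1\le\ell\le2T+1$. Its edges go:

- from the source to each $(I,|I|)$;
- from $(I,\ell)$ to $(J,\ell+|J|)$ whenever $\min J-\max I\ge G$;
- from each $(I,\ell)$ to the sink.

There are $O(T^5)\le n^3$ edges. Patterns correspond to source–sink paths, so the boxes define an integer flow. Repeatedly subtract a path in the support of the flow, with the largest possible multiplicity. Each subtraction removes an edge from the support, so the flow decomposes into at most $n^3$ paths with integer multiplicities. The flow determines how often each interval is used and how many boxes have each load. We may therefore use these patterns and multiplicities in place of the original ones.

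Next observe that $n^{-2}$-even bundles of a common size $q\ge3$, one for each interval of a pattern, can be joined into $q$ chains with that pattern. To do so, apply Lemma 4 to the top section of each bundle and the bottom section of the next.

Put $q_0=\lceil Mn^{-20}\rceil$. Call a pattern *rare* if its multiplicity is positive and less than $q_0$, and *common* if its multiplicity is at least $q_0$. By Lemma 5, split each nonempty $\mathcal P_I$ into $2n^{-3}$-even bundles: one of size $q_0$ for each rare pattern using $I$, and a remainder. This is possible because $B-n^3q_0\ge q_0$. For each rare pattern, join its bundles into $q_0$ chains. Keep as many of these chains as the multiplicity requires, and return the pieces of the others.

Let $X$ be a section of $\mathcal P_I$, and let $R\subseteq X$ be the part used by the chains we kept. It lies in a union of at most $n^3$ families of size $q_0$, each $2n^{-3}$-even. Hence, for every test $z$,
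$$|R|,\ w_z(R)\le2n^3q_0\le4n^{-9}|X|.$$
So the unused pieces of $\mathcal P_I$ form a $2n^{-3}$-even bundle. Its size is the sum of the multiplicities of the common patterns using $I$. By Lemma 5, split it into $3n^{-3}$-even bundles with exactly these sizes. Joining the bundles of each common pattern completes the chain partition. ∎

## 5. Packing intervals

The next lemma adapts an idea from preemptive scheduling, due to Gonzalez and Sahni [7].

**Lemma 9.** Let $I_1,\dots,I_p$ be a list of nonempty intervals, and let $u_1,\dots,u_q$ be positive integers with
$$\sum_i\min(|I_i|,r)\le\sum_j\min(u_j,r)\qquad\text{for all integers }r\ge1. \tag{9}$$
Then the intervals can be cut into subintervals, and these can be distributed among $q$ groups, so that group $j$ has total length at most $u_j+2G$ and any two subintervals in a group are at distance at least $G$.

*Proof.* We use induction on $q$. There is nothing to prove if $p=0$, and (9) forces this when $q=0$. Otherwise put $u=u_q$, let $F(r)$ be the left side of (9), and put $U(r)=\sum_{j<q}\min(u_j,r)$. Then
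$$U(r)\ge F(r)-\min(u,r),$$
and the increments of $U$ are nonnegative, nonincreasing integers. We fill group $q$ so that the function $F'$ of the remaining intervals satisfies $F'\le U$.

Let $J$ be a longest interval of length less than $u$, with $J=\varnothing$ if there is none. Put $b=|J|$.

If no interval has length at least $u$, put $J$ in group $q$. Then $F'(r)=F(r)-r\le U(r)$ for $r\le b$, and $F'$ is constant for $r\geq b$. So $F'\le U$.

Otherwise let $I$ be a shortest interval of length at least $u$, and put $a=|I|$.

- If $a\le u+2G$, put $I$ in group $q$.
- If $a>u+2G$, then more than $u-b$ points of $I$ are at distance at least $G$ from $J$. They form an initial and a final segment of $I$, possibly empty, on opposite sides of $J$. (If $J=\varnothing$, regard all of $I$ as the initial segment.) Put $J$ in group $q$, together with $u-b$ of these points taken from the ends of $I$.

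In both cases group $q$ is as required. What remains of $I$ and $J$ is a single, possibly empty, interval of length at most $a+b-u$. It suffices to check $F'\le U$ when this length equals $a+b-u$, which lies in $[b,a]$.

For $r\le b$ and for $r\ge a$ we then have $F'(r)=F(r)-\min(u,r)\le U(r)$. No other interval has length strictly between $b$ and $a$. So there is an integer $k$ such that every increment of $F'$ on $[b,a]$ is $k$ or $k+1$. Let $b<r<a$. If $U(r)-U(r-1)\ge k+1$, then $U-F'$ is nondecreasing on $[b,r]$. Otherwise it is nonincreasing on $[r,a]$. Either way, $U(r)\ge F'(r)$. ∎

## 6. Proof of Theorem 1

Write $H=H_\mu$. We shall cut the lattice into pieces and distribute them among separated boxes with loads $\mu_i$, so that Lemma 8 applies. The core is packed first, leaving a little room in every box. The remaining sets then fill that room exactly.

### Step 0. Constants and small parts

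By (4), we can choose a constant $\beta\in(0,1/2)$ such that
$$\lambda=\lfloor\beta\sqrt n\rfloor,\qquad\Lambda=\lceil\sqrt n/\beta\rceil$$
satisfy $(1+\delta)E(\lambda)\ge\lambda M$ and $(1+\delta)E(\Lambda)\ge2^n$. Since $\lambda<s<\Lambda$, condition (2) gives $H(\lambda)\ge\lambda M$ and $H(\Lambda)=2^n$. In particular, every part is at most $\Lambda$.

If two parts are at most $\lambda/2$, merge them. This leaves $H(r)$ unchanged for $r\ge\lambda$. For $r<\lambda$, concavity gives $H(r)\ge(r/\lambda)H(\lambda)\ge rM$. So (2) is preserved. Since a chain can be split, it suffices to realize the merged partition. Repeating this, we may assume that the parts are
$$\Lambda\ge\mu_1\ge\dots\ge\mu_N>\lambda/2$$
and possibly one more part $\mu_0\le\lambda/2$. From $\lambda M\le H(\lambda)\le\lambda N+\lambda/2$ we get $N\ge M$. Box $i$ has target load $\mu_i$.

The ratio $E(r)/r$ is nonincreasing. So by (4) there is a constant $\delta_1\in(0,\delta]$ with $rM\ge(1+\delta_1)E(r)$ for all $r\ge\lambda/4$. Hence
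$$H(r)\ge\min\{(1+\delta_1)E(r),\,2^n\}\qquad(r\ge\lambda/4). \tag{10}$$

The proportion of sets outside the core tends to a constant $\varepsilon=\varepsilon(K_0)>0$, and $\varepsilon\to0$ as $K_0\to\infty$. Fix $K_0$ so large that $\varepsilon<1/4$, that $(1-\varepsilon)(1+\delta_1)\ge1$, and that
$$|A_t|<\frac{\beta M}{20G}\qquad\text{whenever }|t|>K-G. \tag{11}$$
Since $K+G\Lambda=O(\sqrt n)$, we have $K+G\Lambda<T$. By (3) there is a constant $\kappa\in(0,1)$ with
$$|A_t|\ge\kappa M\qquad(0\le t\le K+G\Lambda). \tag{12}$$
Finally put $c=\kappa\varepsilon^2/9$. All these constants depend only on $\delta$, and all estimates below are uniform in $\mu$.

### Step 1. Batches

Take the partition of the core given by Lemma 7. There are $O(n)$ nonempty bundles $\mathcal C_{a,b}$, each of size $\Omega(Mn^{-2})$, and $\mathcal C_{1,1}$ is one of them. By Lemma 5, split each into bundles of size $B$, called *batches*, and one *residual bundle*. We choose the residual size in $[n^2B,(n^2+1)B)$ for $\mathcal C_{1,1}$, and in $[B,2B)$ for the others. All these bundles are $2n^{-4}$-even.

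Let $M_0$ be the number of residual pieces and $M'$ the number of batches. Then
$$M=M_0+M'B,\qquad M_0\le2n^2B=o(M).$$

Cut each residual piece into its *central part*, consisting of the sets with $|\rho|\le\lambda/10$, and singletons. This creates $O(n^{3/2}B)\le n^2B$ singletons. Put one central part in each of the boxes $N-M_0+1,\dots,N$. At least $n^2B$ of these boxes hold a piece with rank interval $[-1,1]$. Put the singletons in distinct boxes of that kind. All $M_0$ boxes are then separated and have load at most $\lambda/4$.

### Step 2. Making most rank intervals symmetric

Say that a batch from $\mathcal C_{a,b}$ has *type* $(a,b)$. Uniformly in $a$ and $b$, there are $(1+o(1))M'\alpha_a^-\alpha_b^+$ batches of this type. This number is either zero or $\Omega(n^6)$.

Put $h=\lfloor n^{0.4}\rfloor$ and $k=2\lceil n^{0.3}\rceil$, so that $kG\le h$. Call a batch *low* if $b\le h$, and *long* if $a,b>2h$. By (8):

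- there are $\Theta(n^{-0.2}M')$ low batches;
- all but $O(n^{-0.2}M')$ batches are long;
- for $a,b>2h$, the numbers of batches of types $(a,b)$ and $(b,a)$ have ratio $1+o(1)$, uniformly.

So all but $o(M')$ of the long batches with $a\ne b$ can be arranged in disjoint lists $P_1,\dots,P_k$, in each of which the types alternate between some $(a,b)$ and $(b,a)$. There are $O(n^{-0.3}M')$ lists. We can therefore put a different low batch $P_0$ at the front of each.

In each list, cut $P_i$ for $1\le i\le k$ into a *lower bundle*, with ranks less than $h+iG$, and an *upper bundle*, with ranks at least $h+iG$. Regard all of $P_0$ as a lower bundle. For $1\le i\le k$, pair the lower bundle of $P_{i-1}$ with the upper bundle of $P_i$. Their rank intervals are at distance at least $G$.

Call each such pair a *unit*. The lower bundle of $P_k$ is a unit on its own, as is every batch that belongs to no list. There are exactly $M'$ units. The *span* of a unit is the smallest interval containing its ranks. Denote the spans by $I_1,\dots,I_{M'}$.

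For $2\le i\le k$, the unit formed from $P_{i-1}$ and $P_i$ has a span symmetric about $0$, because the types alternate. It misses exactly $G$ ranks of its span. Thus all but $o(M')$ units have a symmetric span and miss at most $G$ ranks of it.

For $r\ge1$, consider the $r$ consecutive integers from $-\lfloor(r-1)/2\rfloor$ to $\lfloor r/2\rfloor$. A symmetric interval $I$ contains exactly $\min(|I|,r)$ of them. The number of core sets with these ranks is at most $E(r)$, and also at most $(1-\varepsilon+o(1))2^n$. The missing ranks and the exceptional units contribute an error of at most $GM+o(M)(2K+1)=o(2^n)$. Hence, uniformly in $r$,
$$B\sum_{i=1}^{M'}\min(|I_i|,r)\le\min\{E(r),(1-\varepsilon)2^n\}+o(2^n). \tag{13}$$

### Step 3. Packing the core

Put $N'=\lfloor(N-M_0)/B\rfloor$, so that $N'\ge M'$. For $1\le j\le N'$, let *block* $j$ consist of the boxes $(j-1)B+1,\dots,jB$, and put
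$$u_j=\lceil(1-\varepsilon+c)\mu_{jB}\rceil\ge\lambda/4.$$
We check (9) for the spans $I_i$ and the numbers $u_j$.

If $r<\lambda/4$, the right side of (9) is $N'r$ and the left side is at most $M'r$.

If $r\ge\lambda/4$, then monotonicity of the parts gives
$$B\sum_{j=1}^{N'}\min(\mu_{jB},r)\ge\sum_{i=B}^{N-M_0}\min(\mu_i,r)\ge H(r)-(B+M_0)\Lambda=H(r)-o(2^n).$$
Using (10) and $(1-\varepsilon)(1+\delta_1)\ge1$, we obtain
$$\begin{aligned}B\sum_j\min(u_j,r)&\ge(1-\varepsilon+c)H(r)-o(2^n)\\&\ge\min\{E(r),(1-\varepsilon)2^n\}+cE(r)-o(2^n).\end{aligned}$$
Here $E(r)=\Omega(2^n)$ by (4). Comparison with (13) proves (9).

Apply Lemma 9. Cutting a span cuts the bundles of its unit into bundles of size $B$. Whenever such a bundle lies in a subinterval assigned to group $j$, give one of its pieces to each box of block $j$.

These boxes are separated. Two pieces in a box come either from different subintervals in one group or from the two bundles of one unit, and in both cases they are at distance at least $G$. Each box in block $j$ has load at most $u_j+2G$.

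Together with Step 1, this places the whole core in separated boxes. Since $\mu_i>\lambda/2\to\infty$ for $i\ge1$, and box $0$ (if present) is empty,
$$\text{the load of every box } i\text{ is at most }(1-\varepsilon+2c)\mu_i. \tag{14}$$

### Step 4. Filling the boxes exactly

Regard every set outside the core as a singleton piece. Let $d_i$ be $\mu_i$ minus the present load of box $i$. Then $0\le d_i\le\Lambda$. The sum $\sum d_i$ equals the number of sets outside the core, which is $(\varepsilon+o(1))2^n$. By (14), the numbers
$$e_i=d_i-(\varepsilon-2c)\mu_i$$
are nonnegative. Their sum is at most $3c2^n$.

**Boxes with large deficit.** Put $D=\lceil2\varepsilon\Lambda\rceil$. If $d_i>D$, then $e_i\ge\varepsilon\Lambda$. So the number of such boxes is at most
$$\frac{3c2^n}{\varepsilon\Lambda}=\frac{\kappa\varepsilon2^n}{3\Lambda}\le\kappa M.$$
Give each such box one set from each of the layers $A_{K+G},A_{K+2G},\dots,A_{K+d_iG}$. There are enough sets by (12). These boxes are now full and separated, and we have used at most $\varepsilon2^n/3$ sets.

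**The other boxes.** Each remaining box has $d_i\le D$. Their deficits sum to the number $W$ of unused sets, and $W\ge(2/3-o(1))\varepsilon2^n$. Since $s/\Lambda\to\beta\sqrt{\pi/2}$, we have
$$W/D\ge\beta M/3.$$

Put $Q=\beta M/10$. By (11), any $G$ consecutive values of $|\rho|$, all greater than $K-G$, account for fewer than $Q$ sets. List the unused sets as $x_0,\dots,x_{W-1}$ in nondecreasing order of $|\rho|$. Then:

(i) if $p'-p\ge Q$, then $|\rho(x_{p'})|-|\rho(x_p)|\ge G$;

(ii) if $p\ge Q$, then $|\rho(x_p)|>K+G$.

Call a remaining box *exposed* if it contains a core set with $|\rho|>K-G$. There are fewer than $Q$ exposed boxes.

Make $d_i$ tokens for each remaining box $i$. Order the $W$ tokens so that those of each box are consecutive and the exposed boxes come last. Write them row by row in an array with $D$ columns. Then number them $0,\dots,W-1$ column by column, reading each column from top to bottom. Give $x_p$ to the box that owns token $p$. (This is a form of McNaughton's wrap-around rule [13].) Every box $i$ now has load exactly $\mu_i$.

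We check that these boxes are separated. Two tokens of one box lie in different columns, and in equal or adjacent rows. Every column has at least $\lfloor W/D\rfloor$ tokens, so their numbers differ by at least $\lfloor W/D\rfloor-1\ge Q$. By (i), the ranks of the corresponding sets are at distance at least $G$.

A token of an exposed box has at least $W/D-Q-1\ge Q$ rows above it, so its number is at least $Q$. By (ii), the rank of its set is at distance at least $G$ from $[-K,K]$. In a box that is not exposed, all core sets have $|\rho|\le K-G$, while all new sets have $|\rho|>K$. So every box is separated.

### Step 5. Conclusion

The core pieces were obtained from $2n^{-4}$-even bundles of size at least $B$, always by cutting all pieces of a bundle in the same way. So the core pieces with any given rank interval form a $2n^{-4}$-even bundle that is empty or has size at least $B$.

Outside the core, the pieces of any given rank form a whole layer. This is $0$-even and has size at least $Mn^{-3}\ge B$.

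Lemma 8 now shows that $\mu$ is realizable. ∎

## 7. Consequences

*Proof of Corollary 3.* Assume $\gamma<1$ and put $k=\lceil\gamma s/3\rceil$. Note that $N=H_\mu(1)\ge M$. Remove $kM$ units from $\mu$ one at a time, always from a currently largest part, and call the result $\mu'$. A removal changes $H(r)$ only if all parts are at most $r$, in which case $H(r)$ is the sum of the parts. Hence
$$H_{\mu'}(r)=\min\{H_\mu(r),\,2^n-kM\}.$$
Add $k$ to each of the first $M$ entries of $\mu'$, and call the result $\nu$. Then $\sum\nu_i=2^n$ and $\sum|\nu_i-\mu_i|\le2kM\le\gamma2^n$.

For $r\le k$ we have $H_\nu(r)\ge rM$. For $r>k$ we have
$$H_\nu(r)\ge kM+H_{\mu'}(r-k)\ge\min\{kM+E(r-k),\,2^n\}.$$
By (4), $kM-E(k)\ge\delta2^n$ for some $\delta=\delta(\gamma)>0$. Since $E(r)\le E(k)+E(r-k)$, it follows that
$$kM+E(r-k)\ge E(r)+\delta2^n\ge(1+\delta)E(r).$$
Thus $\nu$ satisfies (2), and Theorem 1 applies to its positive parts. ∎

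Finally, Das, Lamaison and Tran [4] asked for the least number of edges in a spanning subgraph of the comparability graph of $2^{[n]}$ with independence number $M$. This is the number of comparable pairs that must be forbidden to force Sperner's bound. Sudakov, Tomon and Wagner [16] showed that it is $(\sqrt{\pi/8}+o(1))2^n\sqrt n$. We obtain the exact value.

**Corollary 10.** Let $n$ be sufficiently large, and write $2^n=qM+b$ with $0\le b<M$. The minimum number of edges is $M\binom q2+bq$.

*Proof.* By Turán's theorem, a graph on $2^n$ vertices with independence number at most $M$ has at least as many edges as a disjoint union of $M$ cliques of sizes $q$ and $q+1$ on $2^n$ vertices. By Corollary 2(a), the comparability graph contains such a union. ∎
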